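\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Multidimensional Thue-Morse Hamiltonian]{On the absolutely continuous spectrum of the multidimensional Thue-Morse Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the separable Thue-Morse Hamiltonian on $\Z^d$, $d\ge3$, almost surely has purely absolutely continuous spectrum, however large the coupling. For $d=2$ we prove that its spectrum is always the closure of its interior.
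\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and let $V:\Z^d\to\R$ be bounded. The {\it discrete Schr\"odinger operator} with {\it potential} $V$ acts on $\ell^2(\Z^d)$ by
$$
(H\psi)(n)=\sum_{|m-n|=1}\psi(m)+V(n)\psi(n).
$$
If $V$ is periodic, the spectrum of $H$ is purely absolutely continuous. We ask whether the potential of a quasicrystal can produce the same spectral type, and whether it can do so at strong coupling.

For $d=1$ it cannot. By Kotani's theorem \cite{K}, an aperiodic ergodic potential with finitely many values almost surely gives no absolutely continuous spectrum. For aperiodic primitive substitutions the spectrum even has Lebesgue measure zero (\cite{LTWW,Lenz}).

For $d\ge2$ the spectral type of quasicrystal models is a long-standing problem, see \cite{DEG,DGS,A}. Rigorous work has concentrated on {\it separable} potentials $V(n)=v_1(n_1)+\dots+v_d(n_d)$. For these the spectrum is a sum of Cantor sets, and the spectral measures are convolutions of singular measures.

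The best studied case is the one where each $v_j$ is a Fibonacci potential. Even-Dar Mandel and Lifshitz \cite{EL} investigated for which couplings the square and cubic Fibonacci models can have an absolutely continuous component. At small coupling the spectrum of the square model is an interval (\cite{DG}), and Damanik, Gorodetski and Solomyak \cite{DGS} proved that its density of states measure is absolutely continuous for almost every pair of small couplings. More recently Leclerc \cite{Le} obtained power Fourier decay for the one-dimensional density of states at small coupling; see also \cite{ARW} for new results on convolutions. The density of states is an average of spectral measures, so its absolute continuity does not determine the spectral type. At large coupling the answer is negative in every fixed dimension, because the box dimension of the one-dimensional spectrum tends to $0$ (\cite{DEGT}).

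We study the Thue-Morse potential. Let $S$ be the substitution $S(+)=+-$, $S(-)=-+$. Let $\Omega\subset\{\pm1\}^\Z$ be its subshift and $\PP$ the unique shift invariant probability measure on $\Omega$. For nonzero real {\it couplings} $\lambda=(\lambda_1,\dots,\lambda_d)$ and $\omega=(\omega_1,\dots,\omega_d)\in\Omega^d$, the {\it $d$-dimensional Thue-Morse Hamiltonian} $H^{(d)}_{\lambda,\omega}$ is the operator with potential
$$
V(n)=\lambda_1\omega_1(n_1)+\dots+\lambda_d\omega_d(n_d).
$$
This potential takes finitely many values and has no nonzero period. For $d=1$ we write $H_{\lambda,\omega}$, and we denote its spectrum, which does not depend on $\omega$, by $\Sigma_\lambda$. Liu and Qu \cite{LQ} found a positive lower bound for $\dim_H\Sigma_\lambda$ independent of $\lambda$, and Liu and Lv \cite{LL} have recently shown that $\dim_H\Sigma_\lambda=1$. For $d=2$, the spectrum was studied numerically in \cite{PEF}.

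Our main result is the following.

\begin{thm}\label{main}
Let $d\ge3$ and let $\lambda_1,\dots,\lambda_d$ be any nonzero real numbers. Then $H^{(d)}_{\lambda,\omega}$ has purely absolutely continuous spectrum for $\PP^{\otimes d}$-almost every $\omega$.
\end{thm}

We deduce it from an estimate for the one-dimensional Green function $G_\omega(z)=\langle\delta_0,(H_{\lambda,\omega}-z)^{-1}\delta_0\rangle$. We write $\EE$ for expectation with respect to $\PP$.

\begin{thm}\label{green}
For any $\lambda\ne0$ and $\gamma<1/2$ there is a constant $C$ such that
$$
\EE\int_\R\eps\,|G_\omega'(x+\ii\eps)|\,dx\le C\Big(\log_2\frac2\eps\Big)^{-\gamma},\qquad 0<\eps\le1.
$$
\end{thm}

In the plane we prove that the spectrum is never a Cantor set.

\begin{thm}\label{plane}
For any nonzero $\lambda_1,\lambda_2$, the spectrum $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ of $H^{(2)}_{\lambda,\omega}$ is the closure of its interior.
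\end{thm}

\begin{rem}
{\rm
1. Theorem \ref{main} has no exceptional set of couplings, and equal couplings are allowed. Averaging over $\omega$ shows that the density of states measure is also absolutely continuous for $d\ge3$ and all couplings.

2. Theorem \ref{green} gives decay without time averaging in one dimension: for $|t|\ge2$ and $\gamma<1/2$ we have $\EE|\langle\delta_0,e^{-\ii tH_{\lambda,\omega}}\delta_0\rangle|\le C(\log|t|)^{-\gamma}$. To see this take $\eps=1/|t|$ in \eqref{kernel} below.

3. Our proof of absolute continuity needs $d\gamma>1$. It therefore just fails for $d=2$, and we do not determine the spectral type in that case.
}
\end{rem}

We now explain the method. Let $h_n(x)$ be the trace of the transfer matrix of $H_{\lambda,\omega}$ across the word $S^n(+)$ at energy $x$. For $n\ge1$ the word $S^n(-)$ is a cyclic permutation of $S^n(+)$, so it has the same trace. These {\it trace polynomials} satisfy (\cite{AP,B})
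\begin{equation}\label{recurrence}
\begin{gathered}
h_1=x^2-\lambda^2-2,\qquad h_2=(x^2-\lambda^2)^2-4x^2+2,\\
2-h_{n+1}=h_{n-1}^2(2-h_n)\qquad(n\ge2).
\end{gathered}
\end{equation}
The key observation of Liu and Qu \cite{LQ} is that a zero of one trace polynomial creates a {\it germ}: near that point the later trace polynomials, suitably rescaled, converge to $2\cos x$. So in a small window of energies the operator resembles a free one, even if $\lambda$ is large. They used this to construct a Cantor subset of the spectrum. We show that the same picture is present at most energies and most scales.

The distance from the free case is measured by $q_n:=h_n^2-2-h_{n+1}$. By \eqref{recurrence},
\begin{equation}\label{deviation}
q_1=4\lambda^2,\qquad h_{n+1}=h_n^2-2-q_n,\qquad q_{n+1}=(2-h_{n+1})q_n\qquad(n\ge1).
\end{equation}
Liu and Lv \cite{LL} use this form of the recurrence. They also use the fact that, while $q_n$ is small, $\log q_n$ follows a mean zero Birkhoff sum over the doubling map. Thus the {\it depth} $-\log q_n$ behaves like a random walk, until $q_n$ becomes large and the description breaks down.

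We show that the convergence at a germ is uniform over all germs. Hence the walk restarts quickly after every breakdown, and it behaves like a reflected walk. Such a walk is near the origin at time $T$ with probability about $T^{-1/2}$, which is the exponent in Theorem \ref{green}. A convolution is smooth at a given scale as soon as one factor is. So the condition $d\ge3$ appears for the same reason as in P\'olya's theorem on transience of random walks.

There are two main difficulties. First, spectral measures are not determined by traces. We handle this with an inequality for Green functions (Lemma \ref{compare}). Second, the factors of a convolution must be compared at the same length scale, and not at the same index $n$. Traces are unbounded on the spectrum (\cite{LQY}), and one step of the recurrence can use up a great many scales. We control this random change of time in Proposition \ref{bootstrap}.

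Section \ref{sec-2} introduces germs and flat energies, states three lemmas, and derives Theorems \ref{main} and \ref{green} from them. The first two lemmas are proved in Section \ref{sec-3} and the third in Section \ref{sec-4}. Section \ref{sec-5} contains the proof of Theorem \ref{plane}.

\section{Germ, flatness, proof of Theorems \ref{main} and \ref{green}}\label{sec-2}

In this section we code the spectrum by binary digits and describe the germs. We then define flatness, state the main lemmas and prove the two theorems.

Fix $\lambda\ne0$. Constants $C,c>0$ may change from line to line and may depend on $\lambda$, unless they are called absolute. A function is {\it real holomorphic} if it is holomorphic and takes real values on the real axis. Let $\mu_\omega$ be the spectral measure of $H_{\lambda,\omega}$ for $\delta_0$, and let $\nu=\EE\mu_\omega$ be the density of states measure. Put
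$$
g(z)=\EE G_\omega(z)=\int\frac{d\nu(E)}{E-z},\qquad \sigma_n=\{x\in\R:|h_n(x)|\le2\}.
$$
Let $Z$ be the set of all zeros of all $h_n$, $n\ge1$. Besides \eqref{recurrence} we use the following known facts.

\begin{itemize}
\item[(K1)] The normalized counting measures of the zeros of $h_n$ converge weakly to $\nu$, and the support of $\nu$ is $\Sigma_\lambda$. Indeed, these zeros are the eigenvalues of the operator on the block $S^n(+)$ with boundary condition $\psi(j+2^n)=\ii\psi(j)$; see \cite{CL,Te}.
\item[(K2)] $Z\subset\Sigma_\lambda$ (\cite{AP,B}). Together with (K1) this gives $\overline Z=\Sigma_\lambda$.
\item[(K3)] For a periodic Schr\"odinger operator on $\Z$, each diagonal Green function has nonzero, purely imaginary boundary values at almost every point of the spectrum (\cite[Chapter 7]{Te}). If the period is $S^n(+)$ or $S^n(-)$, $n\ge1$, the spectrum is $\sigma_n$.
\end{itemize}

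\subsection{Cells and germs}\

The set $\{h_2\le2\}$ consists of the intervals $J_1=[\sqrt{1+\lambda^2}-1,\sqrt{1+\lambda^2}+1]$ and $J_0=-J_1$. On $J_0\cup J_1$ we have $h_n\le2$ for $n\ge2$ by \eqref{recurrence}, and so $q_n\ge0$ for $n\ge1$ by \eqref{deviation}. Therefore, if $a\in J_0\cup J_1$ and $h_n(a)=0$, then
\begin{equation}\label{at-zero}
h_{n+1}(a)\le-2,\qquad h_j(a)=2\quad(j\ge n+2).
\end{equation}

We define $2^n$ closed intervals $J_{b_1\cdots b_n}$, $b_i\in\{0,1\}$, called {\it cells of level $n$}, with two properties. Each cell has exactly one zero of $h_n$, which is an interior point, and $h_j=2$ at its endpoints for all $j>n$. This is true for $J_0$ and $J_1$. Given $J_{b_1\cdots b_n}$, cut it at the zero of $h_n$ into a left part $J_{b_1\cdots b_n0}$ and a right part $J_{b_1\cdots b_n1}$. On each part, $h_{n+1}$ equals $2$ at the old endpoint and is at most $-2$ at the new one. So it vanishes inside each part, and only once because $\deg h_{n+1}=2^{n+1}$. With \eqref{at-zero} this completes the induction.

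The construction shows that all zeros of $h_n$ are simple and lie in $J_0\cup J_1$. It also shows that on $J_{b_1\cdots b_{n+1}}$ we have $h_n\ge0$ if $b_n=b_{n+1}$, and $h_n\le0$ otherwise. (For $n=1$ this is checked directly.)

Let $\theta=0.b_1b_2\cdots$ be uniformly distributed in $(0,1)$, so that its binary digits are independent and fair. We discard dyadic rationals, and write $\bP,\bE$ for probability and expectation over $\theta$. Put $I_n=J_{b_1\cdots b_n}$, and let $E(\theta)$ be the limit of the left endpoints of the $I_n$. The rule of signs above says that
\begin{equation}\label{sign}
h_n(E(\theta))\cos(2^n\pi\theta)\ge0\qquad(n\ge1).
\end{equation}
The distance from $E(\theta)$ to the zero of $h_n$ in $I_n$ has expectation at most $\bE|I_n|=4\cdot2^{-n}$. By (K1), {\it the law of $E(\theta)$ is $\nu$}.

Now let $h_m(a)=0$. Then $2-h_{m+2}=h_m^2(2-h_{m+1})$ has a zero of order exactly two at $a$. By \eqref{recurrence} and \eqref{at-zero}, for $n\ge m+3$,
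\begin{equation}\label{germ-def}
h_n(a+u)=2-\rho_n^2u^2+O(u^3),\qquad \rho_n=\rho_n(a)>0,\qquad\rho_{n+1}=2\rho_n.
\end{equation}
This is a {\it germ} in the sense of \cite{LQ}, with {\it scaling factors} $\rho_n$.

\begin{lem}\label{germ}
There is an absolute constant $k_0\ge3$ with the following property. If $h_m(a)=0$ and $n\ge m+k_0$, then on the disc $|z-a|\le2/\rho_n$ there is a real holomorphic function $\phi$ with $\phi(a)=0$ and
$$
h_n=2\cos\phi,\qquad\Big|\frac{\phi'}{\rho_n}-1\Big|\le\frac1{10},\qquad|q_n|\le2^{-3(n-m)^2/4}.
$$
In particular $h_n$ has a zero in $(a,a+1.8/\rho_n)$.
\end{lem}

Convergence to $2\cos x$ is proved in \cite{LQ} for germs that satisfy a bound on their Taylor coefficients. A decay of $q_n$ of this type, with a constant depending on the starting band, is in \cite{LL}. What we need is that the lemma holds at every point of $Z$ with the same $k_0$.

\subsection{Flatness and consequences}\

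The next lemma says that Green functions vary slowly wherever some periodic approximation has almost no gaps.

\begin{lem}\label{compare}
For $N\ge1$ and $z=x+\ii\eps$ with $\eps>0$,
$$
\eps\,\EE|G_\omega'(z)|\le3\beta_N(z)\im g(z)+\frac{112}{2^N\eps},\quad\text{where}\quad\beta_N(z)=\frac1\pi\int_{\R\setminus\sigma_N}\frac{\eps\,dt}{|t-z|^2}.
$$
\end{lem}

Given $0<\eps\le1$, we always write $T=\log_2(2/\eps)$. We call $E\in\R$ {\it $\eps$-flat} if for some $N\ge1$
\begin{equation}\label{flat}
\big|[E-T^2\eps,E+T^2\eps]\setminus\sigma_N\big|\le\frac\eps T\quad\text{and}\quad\nu([E-\eps,E+\eps])\ge T^32^{-N}.
\end{equation}
Most of the work goes into the following lemma.

\begin{lem}\label{key}
Let $\gamma<1/2$. For all sufficiently small $\eps$,
$$
\nu\{E: E\text{ is not $\eps$-flat}\}\le T^{-\gamma}.
$$
\end{lem}

\subsection{Proof of Theorems \ref{main} and \ref{green}}\

\begin{proof}[Proof of Theorem \ref{green}]
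The Borel transform $F$ of any probability measure satisfies $\eps|F'(x+\ii\eps)|\le\im F(x+\ii\eps)$. Hence
$$
\psi(x):=\frac{\eps\,\EE|G_\omega'(x+\ii\eps)|}{\im g(x+\ii\eps)}\le1,
$$
and the quantity to be estimated equals
$$
\int\Big(\int_\R\frac{\eps\,\psi(x)}{(x-E)^2+\eps^2}\,dx\Big)d\nu(E).
$$
The inner integral is at most $\pi$, so we may assume that $\eps$ is small.

Let $E$ be $\eps$-flat and $|x-E|\le T\eps$. The two inequalities in \eqref{flat} give
$$
\beta_N(x+\ii\eps)\le\frac CT,\qquad\eps\im g(x+\ii\eps)\ge\frac{T^32^{-N}}{(T+1)^2+1}\ge cT2^{-N}.
$$
By Lemma \ref{compare}, $\psi(x)\le C/T$. The region $|x-E|>T\eps$ contributes at most $2/T$ to the inner integral. So the inner integral is at most $C/T$ for flat $E$, and Lemma \ref{key} deals with the remaining $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu_j$ and $G_j$ be the spectral measure and the Green function of $H_{\lambda_j,\omega_j}$ at the origin. The operator $H^{(d)}_{\lambda,\omega}$ is the sum of the $H_{\lambda_j,\omega_j}$ acting on the different factors of $\ell^2(\Z)^{\otimes d}$. So its spectral measure for $\delta_0$ is $\mu_1*\cdots*\mu_d$. Its spectral measure for any other $\delta_n$ has the same distribution, and the $\delta_n$ form a countable basis. It is therefore enough to prove that $\mu=\mu_1*\mu_2*\mu_3$ is almost surely absolutely continuous.

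We use Calder\'on's reproducing formula. Let $P_\eps$ be the Poisson kernel and $W_\eps=-\eps\,\partial_\eps P_\eps$. Since $\pi P_\eps*\mu_j(x)=\im G_j(x+\ii\eps)$, we have
\begin{equation}\label{kernel}
\widehat{W_\eps}(\xi)=\eps|\xi|e^{-\eps|\xi|},\qquad\|W_\eps*\mu_j\|_{L^1}\le\frac1\pi\int\eps|G_j'(x+\ii\eps)|\,dx.
\end{equation}
Take $\gamma=2/5$. By independence and Theorem \ref{green},
$$
\EE\int_0^1\prod_{j=1}^3\|W_\eps*\mu_j\|_{L^1}\frac{d\eps}\eps\le C\int_1^\infty T^{-6/5}\,dT<\infty.
$$
Hence almost surely the integral
$$
f=\frac{27}2\int_0^1(W_\eps*\mu_1)*(W_\eps*\mu_2)*(W_\eps*\mu_3)\frac{d\eps}\eps
$$
converges absolutely in $L^1(\R)$. By \eqref{kernel},
$$
\hat\mu(\xi)-\hat f(\xi)=\hat\mu(\xi)\Big(1+3|\xi|+\frac92\xi^2\Big)e^{-3|\xi|}.
$$
Thus the finite signed measure $\mu-f\,dx$ has an integrable Fourier transform. It is absolutely continuous, and so is $\mu$.
\end{proof}

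\section{Proof of Lemmas \ref{germ} and \ref{compare}}\label{sec-3}

We first show that all germs obey the same bound, because trace polynomials have only real zeros. Then we compare $G_\omega$ with periodic Green functions.

\subsection{Uniform control of germs}\

\begin{proof}[Proof of Lemma \ref{germ}]
All constants in this proof are absolute. For $n\ge m+3$ put $Q_n(x)=h_n(a+x/\rho_n)$. Then $Q_n(x)=2\prod_j(1-x/\xi_j)$ with real $\xi_j$, and \eqref{germ-def} says that $\sum\xi_j^{-1}=0$ and $\sum\xi_j^{-2}=1$. As in the classical theory of the Laguerre-P\'olya class, the inequality $|(1-u)e^u|\le e^{|u|^2/2}$ gives
$$
|Q_n(x)|\le2e^{|x|^2/2}\qquad(x\in\mathbb C).
$$
By Cauchy's estimates,
\begin{equation}\label{taylor}
|Q_n(x)-2+x^2|\le C|x|^3,\qquad|2-Q_n(x)|\le C|x|^2\qquad(|x|\le3).
\end{equation}

Let $|x|\le3$ and $z=a+x/\rho_n$. Then $h_j(z)=Q_j(2^{j-n}x)$ for $j\ge m+3$. In particular $|q_{m+3}(z)|=|h_{m+3}^2(z)-2-h_{m+4}(z)|\le C$. By \eqref{deviation} and \eqref{taylor},
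\begin{equation}\label{q-small}
|q_n(a+x/\rho_n)|\le C\prod_{j=m+4}^nC4^{j-n}\le C^{n-m}2^{-(n-m)^2}.
\end{equation}
This gives the bound on $q_n$ when $n-m$ is large.

Let $f(u)=u^2-2$, and let $f^i$ be its $i$-th iterate. For fixed $i$, \eqref{deviation} and \eqref{q-small} show that
$$
Q_n(x)-f^i\big(Q_{n-i}(2^{-i}x)\big)\to0\qquad\text{as }n-m\to\infty.
$$
By \eqref{taylor}, $Q_{n-i}(2^{-i}x)=2-4^{-i}(x^2+O(2^{-i}))$. Since $f^i(2\cos u)=2\cos2^iu$, we have $f^i(2-4^{-i}v)\to2\cos\sqrt v$ as $i\to\infty$, uniformly for bounded $v$. Choosing first $i$ and then $n-m$ large, we conclude that $Q_n(x)\to2\cos x$ as $n-m\to\infty$. The convergence is uniform in $|x|\le3$, and in $a$, $m$ and $\lambda$.

By the maximum principle, $(2-Q_n(x))/x^2$ converges uniformly on $|x|\le3$ to $(2\sin(x/2)/x)^2$, which has no zero there. So for large $n-m$ the function
$$
\varphi(x)=2\arcsin\Big(\frac x2\sqrt{(2-Q_n(x))/x^2}\Big)
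$$
is real holomorphic on $|x|\le3$, where the square root equals $1$ at $0$. It satisfies $Q_n=2\cos\varphi$ and converges uniformly to $x$. Hence $|\varphi'-1|\le1/10$ on $|x|\le2$ for large $n-m$. Put $\phi(z)=\varphi(\rho_n(z-a))$. The last assertion holds because $0.9\cdot1.8>\pi/2$.
\end{proof}

Closeness to a cosine survives a limited number of further steps.

\begin{lem}\label{cheb}
Let $x,\phi\in\R$, $h_n(x)=2\cos\phi$ and $|q_n(x)|\le\delta\le6^{-p}$. Then $|h_{n+i}(x)-2\cos2^i\phi|\le6^i\delta$ for $0\le i\le p$.
\end{lem}

\begin{proof}
Call the left side $e_i$. By \eqref{deviation}, $e_{i+1}\le(4+e_i)e_i+|q_{n+i}(x)|$ and $|q_{n+i+1}(x)|\le(4+e_{i+1})|q_{n+i}(x)|$. By induction, $e_i$ and $|q_{n+i}(x)|$ are both at most $6^i\delta\le1$.
\end{proof}

\subsection{Comparison with periodic operators}\

\begin{proof}[Proof of Lemma \ref{compare}]
Write $\beta=\beta_N(z)$. Let $F$ be a diagonal Green function of the periodic operator with period $S^N(+)$ or $S^N(-)$. We claim that
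\begin{equation}\label{periodic}
\eps|F'(z)|\le3\beta\im F(z).
\end{equation}
If $\beta>1/2$, this follows from $\eps|F'|\le\im F$. Otherwise we use the exponential representation of $F$, as in \cite{GS}. The harmonic function $\arg F-\pi/2$ is the Poisson integral of a function $\xi$ with $|\xi|\le\pi/2$. By (K3), $\xi=0$ almost everywhere on $\sigma_N$. Therefore
$$
\Big|\arg F(z)-\frac\pi2\Big|\le\frac{\pi\beta}2\le\frac\pi4,\qquad\eps\Big|\frac{F'(z)}{F(z)}\Big|=\frac\eps\pi\Big|\int\frac{\xi(t)\,dt}{(t-z)^2}\Big|\le\frac{\pi\beta}2.
$$
The first inequality gives $|F|\le\sqrt2\im F$, and \eqref{periodic} follows from the second.

Every $\omega\in\Omega$ is a concatenation of blocks $S^N(\pm)$. Let $B\subset\Z$ be the set of sites of one block. Let $H^B$ be the $2^N$-periodic operator whose potential equals $\lambda\omega$ on $B$. Denote the diagonal Green functions of $H_{\lambda,\omega}$ and $H^B$ at the site $j$ by $G_{\omega,j}$ and $F_j$.

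Removing the two bonds that leave $B$ changes each of the two operators by rank four, and afterwards they agree on $\ell^2(B)$. So the compression to $\ell^2(B)$ of the difference of their resolvents has rank at most $8$ and norm at most $2/\im z$. It follows that
$$
\sum_{j\in B}|G_{\omega,j}(z)-F_j(z)|\le\frac{16}{\im z}.
$$
Cauchy's formula on a circle of radius $\eps/2$ gives $\sum_{j\in B}\eps|G_{\omega,j}'(z)-F_j'(z)|\le64/\eps$. With \eqref{periodic} and $\beta\le1$ we obtain
$$
\sum_{j\in B}\eps|G_{\omega,j}'(z)|\le3\beta\sum_{j\in B}\im G_{\omega,j}(z)+\frac{112}\eps.
$$
Sum this over the blocks contained in $[1,L]$. At most $2^{N+1}$ sites of $[1,L]$ are left out, and each contributes at most $1/\eps$. Now take expectations, use shift invariance, divide by $L$ and let $L\to\infty$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{sec-4}

In this section $E=E(\theta)$, and $T$ is assumed to be sufficiently large. We fix the parameters
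$$
s=\lceil20\log_2T\rceil,\quad k=\lceil s^{2/3}\rceil,\quad\kappa=T^{-10},\quad\eta=2^{-k^2/2},\quad\Lambda=4^k.
$$
They are chosen so that $k=o(s)$ and $s=o(k^2)$. Thus $\eta$ is smaller than any fixed power of $1/T$. Also $\Lambda=T^{o(1)}$, while $2^k$ is larger than any fixed power of $s$.

\subsection{Length of cells}\

We begin with a bound that does not require $q_n$ to be small. Let $r_n$ be the largest $r\ge0$ such that $n-2i\ge1$ and $b_{n-2i}\ne b_{n-2i+1}$ for all $0\le i<r$. Then
\begin{equation}\label{r-tail}
\bP(r_n\ge r)\le2^{-r}.
\end{equation}

\begin{lem}\label{length}
Let $1\le m\le n$ and $K>0$. If $|h_m'|,|h_{m+1}'|\le K$ on $[E-1/K,E+1/K]$, then
$$
\log_2\frac1{|I_n|}\le\log_2K+C\sum_{j=m}^n2^{r_j}.
$$
\end{lem}

\begin{proof}
We first recall why $h_j(E)$ and $h_{j+1}(E)$ cannot both be less than $-2$ (compare \cite{AP,LQY}). If they were, the same would hold on a neighborhood of $E$. By \eqref{recurrence}, all later traces would be less than $-2$ on that neighborhood. But $h_{l+1}=2$ at the left endpoint of $I_l$, and these endpoints tend to $E$.

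Put $u_j=4\max(2,|h_j(E)|)$, and let $j\ge3$. If $h_j(E)\ge-2$, then $u_j=8$. Otherwise $b_j\ne b_{j+1}$, so $r_j=r_{j-2}+1$. In this case also $h_{j-1}(E)\ge-2$, so \eqref{recurrence} gives $|h_j(E)|\le4h_{j-2}(E)^2$ and $u_j\le u_{j-2}^2$. Since $u_1,u_2\le C$, induction gives
\begin{equation}\label{u-bound}
\log_2u_j\le C2^{r_j}.
\end{equation}

For $x\in I_n$ let $\delta_j=\max_{i=j,j+1}|h_i(x)-h_i(E)|$. By \eqref{recurrence} and the mean value theorem, $\delta_j\le1$ implies $\delta_{j+1}\le u_j^2u_{j+1}\delta_j$. Suppose that
$$
K|I_n|\prod_{j=m}^{n-1}u_j^2u_{j+1}\le1.
$$
Then $\delta_m\le K|I_n|$, and by induction $\delta_n\le1$ for all $x\in I_n$. This is impossible, since on $I_n$ the polynomial $h_{n+1}$ takes the value $2$ and a value at most $-2$. So the reverse inequality holds, and \eqref{u-bound} finishes the proof.
\end{proof}

\subsection{Regular levels}\

We say that the level $n$ is {\it regular with factor $\rho$} if on the disc $|z-E|\le\kappa/\rho$ there is a real holomorphic function $\phi$ with
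$$
h_n=2\cos\phi,\qquad|\phi'/\rho-1|\le1/2,\qquad|q_n|\le\eta.
$$

\begin{lem}\label{regular}
Let $n$ be regular with factor $\rho$, and let $U=[E-\kappa/\rho,E+\kappa/\rho]$. Then

1) $\phi(E)\equiv\pm2^n\pi\theta+O(2^{-s})\pmod{2\pi}$ for one choice of sign.

2) $2^{-s-2}\le\rho|I_{n+s}|\le2^{-s+5}$.

3) $|U\setminus\sigma_{n+2s}|\le\eta^{1/3}/\rho$.

4) $|h_n'|,|h_{n+1}'|\le K$ on $[E-1/K,E+1/K]$, where $K=C\rho/\kappa$.
\end{lem}

\begin{proof}
Since $6^{2s}\le\eta^{-0.1}$, Lemma \ref{cheb} gives
\begin{equation}\label{shadow}
|h_{n+i}-2\cos2^i\phi|\le\eta^{0.9}\quad\text{on }U,\qquad0\le i\le2s.
\end{equation}

1) Define $\alpha_i,\alpha_i'\in[0,\pi]$ by $\cos\alpha_i=\cos2^i\phi(E)$ and $\cos\alpha_i'=\cos2^{n+i}\pi\theta$. Both sequences are orbits of the map $\alpha\mapsto\pi-|\pi-2\alpha|$. If $\alpha_i$ and $\alpha_i'$ lie strictly on opposite sides of $\pi/2$, then \eqref{sign} and \eqref{shadow} give $|\alpha_i-\pi/2|\le\eta^{0.9}$. So in all cases
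$$
|\alpha_i-\alpha_i'|\le\tfrac12|\alpha_{i+1}-\alpha_{i+1}'|+2\eta^{0.9}\qquad(0\le i<s).
$$
Hence $|\alpha_0-\alpha_0'|\le\pi2^{-s}+4\eta^{0.9}$.

2) The cell $I_{n+s}$ contains $E$, and it contains exactly two zeros of $h_{n+s+1}$. Consider either of the two intervals of length $4\pi2^{-s}/\rho$ with endpoint $E$. It lies in $U$, and $2^{s+1}\phi$ increases on it by at least $4\pi$. By \eqref{shadow} it contains three zeros of $h_{n+s+1}$, so it is not contained in $I_{n+s}$. This proves the upper bound, and also that $I_{n+s}\subset U$. The oscillation of $h_{n+s+1}$ on $I_{n+s}$ is at least $4$. So $2^{s+1}\phi$ increases by at least $1$ on $I_{n+s}$, which gives the lower bound.

3) On $U\setminus\sigma_{n+2s}$, the function $2^{2s}\phi$ is within $C\eta^{0.45}$ of $\pi\Z$, by \eqref{shadow}. Its derivative on $U$ is at least $2^{2s-1}\rho$, and its range has length at most $2^{2s}$. So the set has measure at most $C\eta^{0.45}/\rho$.

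4) On the disc $|\im\phi|\le2\kappa$, so $h_n$ and $h_{n+1}$ are bounded there by an absolute constant. Apply Cauchy's estimate.
\end{proof}

Next we give a condition on the digits of $\theta$ that guarantees regularity. For $l\ge0$ put
$$
\theta_l=0.b_{l+1}\cdots b_{l+s}1,\qquad\zeta_l=\log_2|\cot\pi\theta_l|,\qquad M_n=\sum_{l=0}^{n-1}\zeta_l.
$$
Note that $|\zeta_l|\le s$. We call $j>k$ a {\it seed} if $b_{j-k+1}\cdots b_j=10\cdots0$. A seed $j$ {\it supports} the level $n\ge j$ if $M_i\ge M_j$ for all $j\le i\le n$. We write $\|\cdot\|$ for the distance to $\Z$.

\begin{prop}\label{persist}
Assume that $\|2^i\theta\|\ge T^{-4}$ for $0\le i\le3T$. If the seed $j$ supports a level $n\le2T$, then there is $\rho>0$ such that every level $i\in[j,n]$ is regular with factor $2^i\rho$.
\end{prop}

\begin{proof}
We use the identity $2|\sin x|=|\tan x|\,|\sin2x|/|\sin x|$, in which the quotient of sines telescopes along the orbit. By the assumption, $\log_2|\tan2^l\pi\theta|=-\zeta_l+O(T^42^{-s})$. So for $j-1\le i\le n$,
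\begin{equation}\label{product}
\log_2\prod_{l=j-1}^{i-1}4\sin^2(2^l\pi\theta)=-2(M_i-M_{j-1})+O(s)\le Cs,
\end{equation}
where the last step uses that $j$ supports $n$.

Let $a$ be the zero of $h_{j-k}$ in $I_{j-k}$, and let $\rho_i=\rho_i(a)$. Let $\Delta_i$ be the disc $|z-E|\le\kappa/\rho_i$. We prove by induction that for $j-1\le i\le n$ there is a real holomorphic $\phi_i$ on $\Delta_i$ such that, on $\Delta_i$,
\begin{equation}\label{induction}
\begin{gathered}
h_i=2\cos\phi_i,\qquad\Big|\frac{\phi_i'}{\rho_i}-1\Big|\le\frac1{10}+\frac i{T^2},\\
|q_i|\le2^{-2k^2/3}\prod_{l=j-1}^{i-1}(1+T^{-2})\,4\sin^2(2^l\pi\theta).
\end{gathered}
\end{equation}
By \eqref{product} and $s=o(k^2)$, \eqref{induction} implies that $i$ is regular with factor $\rho_i$.

Since $j$ is a seed, $a$ is the left endpoint of $I_{j-1}$ and of $I_j$. The right endpoint of $I_j$ is the first zero of $h_{j-1}$ to the right of $a$. Lemma \ref{germ} at level $j-1$ gives $|E-a|\le1.8/\rho_{j-1}$. So $\Delta_{j-1}$ lies in the disc of that lemma, and \eqref{induction} holds for $i=j-1$.

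Assume \eqref{induction} for some $i<n$. By Lemma \ref{regular} 1),
\begin{equation}\label{phase}
\phi_i\equiv\pm2^i\pi\theta+O(\kappa)\pmod{2\pi}\qquad\text{on }\Delta_i.
\end{equation}
Hence $|\sin2\phi_i(E)|\ge T^{-4}$, and $y_0=\cos2\phi_i(E)$ is at distance at least $T^{-8}/2$ from $\pm1$. Let $A$ be the branch of $\arccos$ on $|y-y_0|\le T^{-8}/4$ with $A(y_0)=2\phi_i(E)$. It satisfies $|A'|\le CT^4$. On $\Delta_i$, both $\cos2\phi_i$ and $h_{i+1}/2=\cos2\phi_i-q_i/2$ are within $C\kappa$ of $y_0$. So $\phi_{i+1}=A(h_{i+1}/2)$ is real holomorphic on $\Delta_i$, and $|\phi_{i+1}-2\phi_i|\le CT^4\eta$. By Cauchy's estimate,
$$
|\phi_{i+1}'-2\phi_i'|\le CT^4\eta\rho_i/\kappa\le T^{-2}\rho_{i+1}\qquad\text{on }\Delta_{i+1}.
$$
Finally, \eqref{phase} and $|\sin2^i\pi\theta|\ge T^{-4}$ give
$$
|2-h_{i+1}|=|4\sin^2\phi_i+q_i|\le(1+T^{-2})\,4\sin^2(2^i\pi\theta)\qquad\text{on }\Delta_i.
$$
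With \eqref{deviation} this proves \eqref{induction} for $i+1$.
\end{proof}

\subsection{Depth}\

Define the {\it depth} of the level $n$ by
$$
D_n=\max\{M_n-M_j: j\text{ is a seed that supports }n\},
$$
with $D_n=0$ if there is no such seed. For $n\ge0$ let $\F_n$ be the $\sigma$-algebra generated by $b_1,\dots,b_{n+s}$. Then $D_n$ is $\F_n$-measurable.

\begin{lem}\label{depth}
Let $0\le m<n$.

1) $|D_n-D_m|\le\max_{m\le i\le i'\le n}|M_{i'}-M_i|\le s(n-m)$.

2) If $D_i>0$ for all $m<i\le n$, then some seed $j\le m$ supports $n$.

3) If $n\le T^2$ and $x\ge1$, then $\bP(D_n\le x\mid\F_m)\le\Lambda x/\sqrt{n-m}$.
\end{lem}

\begin{proof}
1) Call the maximum $\delta$. If $D_m>\delta$, then the seed that realizes $D_m$ also supports $n$, so $D_n\ge D_m-\delta$. If $D_n>\delta$, then the seed that realizes $D_n$ is smaller than $m$ and supports $m$, so $D_m\ge D_n-\delta$. In the other cases these two inequalities are trivial.

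2) Let $j$ be the smallest seed that supports $n$. If $j>m$, then $D_j>0$, so a smaller seed supports $j$. That seed supports $n$ too, a contradiction.

3) We may assume $n-m\ge\Lambda^2$. Put $L=\lfloor(n-m)/2\rfloor$. We read the digits backwards, as in Gordin's method \cite{Go}. Let $V_i=M_n-M_{n-i}$, and let $\mathcal H_i$ be generated by the $b_l$ with $l>n-i$. Changing $b_{l+1}$ moves $\theta_l$ by $1/2$ and reverses the sign of $\zeta_l$. So $(V_i)$ is a martingale for $(\mathcal H_i)$, with $V_0=0$ and steps at most $s$.

Put $p=s2^k$. For $0\le r\le p$ let $\upsilon_r$ be the first $i$ with $V_i>x+2rks$, or $\infty$ if there is none. If $\upsilon_r\le L$ and $n-\upsilon_r$ is a seed, then this seed supports $n$ and $D_n>x$. So $D_n\le x$ implies one of the following events:
\begin{itemize}
\item[(a)] $\upsilon_p\le L$, and none of the $n-\upsilon_r$ with $r<p$ is a seed;
\item[(b)] $V_i\le y:=x+2pks$ for all $i\le L$.
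\end{itemize}
Both events depend only on digits $b_l$ with $l>n-L-k\ge m+s$. So they are independent of $\F_m$.

Whether $n-\upsilon_r$ is a seed is decided by the $k$ digits that are read just after time $\upsilon_r$. These digits are independent of $\mathcal H_{\upsilon_r}$, and $\upsilon_{r+1}\ge\upsilon_r+k$. Hence (a) has probability at most $(1-2^{-k})^p\le e^{-s}\le T^{-20}$.

For (b), let $\upsilon$ be the minimum of $L$ and the first time at which $V$ leaves $[-\sqrt L,y]$. Then $V_\upsilon$ has mean zero and lies in $[-\sqrt L-s,y+s]$. Therefore
$$
\bP(V_\upsilon<-\sqrt L)\le\frac{y+s}{\sqrt L},\qquad\bE V_\upsilon^2\le(y+s)(\sqrt L+s).
$$
If $b_{l+2}=b_{l+3}$, then $|\zeta_l|\ge\log_2\cot(\pi/8)>1$. So $(V_{i+1}-V_i)^2\ge\chi_i$, where $\chi_i$ is the indicator of $b_{n-i+1}=b_{n-i+2}$. The variable $\chi_i$ is $\mathcal H_i$-measurable, is independent of $\mathcal H_{i-1}$ and has mean $1/2$. By optional stopping,
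$$
\bE V_\upsilon^2=\bE\sum_{i=1}^\upsilon(V_i-V_{i-1})^2\ge\bE\sum_{i=1}^\upsilon\chi_i-1=\frac12\bE\upsilon-1.
$$
So (b) has probability at most $\bE\upsilon/L+\bP(V_\upsilon<-\sqrt L)\le Cy/\sqrt L$. Since $y\le3ks^22^kx$ and $ks^22^k=o(\Lambda)$, the claim follows.
\end{proof}

\subsection{From levels to scales}\

The scale of the level $n\ge0$ is recorded by
$$
t_n=\log_2\frac2{|I_{n+s}|}.
$$
This is nonnegative, nondecreasing in $n$ and $\F_n$-measurable. For $n<0$ we put $t_n=D_n=0$ and let $\F_n$ be trivial. For $n\ge0$ let
$$
X_n=\Lambda\sum_{i=\max(1,n-\Lambda)}^{n+s}2^{\min(r_i,s)}.
$$
The variable $\min(r_i,s)$ depends only on digits $b_l$ with $l>i-2s$. With \eqref{r-tail} this shows that
\begin{equation}\label{X}
X_n\text{ is independent of }\F_{n-2\Lambda},\qquad\bE X_n\le\Lambda^3.
\end{equation}

Let $\G$ be the event on which the following hold.
\begin{itemize}
\item[(G1)] $\|2^i\theta\|\ge T^{-4}$ for $0\le i\le3T$, and $r_i\le s$ for $1\le i\le3T$.
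\item[(G2)] $|D_n-D_m|\le s^2\sqrt{n-m}$ for $0\le m\le n\le2T$.
\item[(G3)] $t_n-t_m\ge n-m-s$ for $0\le m\le n\le2T$.
\item[(G4)] For $\Lambda\le n\le2T$ there is a seed in $[n-\Lambda,n-1]$.
\end{itemize}

\begin{lem}\label{clock}
We have $\bP(\G^c)\le T^{-2}$. On $\G$, for $0\le m\le n\le2T$,

1) $t_n-t_{n-1}\le X_n$, and $t_n-t_{n-1}\le8$ if $D_n>0$.

2) $t_n-t_m\le n-m+7+2\sum_{m<i\le n,\ D_i=0}X_i$.
\end{lem}

\begin{proof}
The probability that (G1) fails is $O(T^{-3})$. Azuma's inequality for the martingale $V$ above gives $\bP(|M_n-M_m|>s^2\sqrt{n-m})\le2e^{-s^2/2}$. By Lemma \ref{depth} 1), (G2) fails with probability $O(T^2e^{-s^2/2})$. Since $\bE(|I_{n+s}|/|I_{m+s}|)=2^{m-n}$, Markov's inequality shows that (G3) fails with probability $O(T^22^{-s})$. Using disjoint blocks of $k$ digits, (G4) fails with probability $O(T(1-2^{-k})^{\Lambda/(2k)})$. The sum of these bounds is less than $T^{-2}$.

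From now on assume $\G$. Suppose that $m<n$ and that $D_i>0$ for all $m<i\le n$. Then Lemma \ref{depth} 2), Proposition \ref{persist} and Lemma \ref{regular} 2) give
\begin{equation}\label{run}
t_n-t_m\le n-m+7.
\end{equation}
This proves the second statement of 1).

If $n\ge\Lambda$, take a seed $j\in[n-\Lambda,n-1]$. It supports itself, so $j$ is regular with some factor $\rho$. By Lemma \ref{regular} 2), $t_{n-1}\ge t_j\ge\log_2\rho$. By Lemma \ref{regular} 4) and Lemma \ref{length},
$$
t_n\le\log_2\rho+Cs+C\sum_{i=j}^{n+s}2^{r_i}\le t_{n-1}+X_n.
$$
If $n<\Lambda$, apply Lemma \ref{length} from level $1$ with $K=C$, which gives $t_n\le X_n$. This proves 1).

For 2), split $(m,n]$ into levels of depth zero and maximal runs of levels of positive depth. Use 1) for the former and \eqref{run} for the latter. The number of runs exceeds the number of levels of depth zero by at most one, and $X_i\ge7$.
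\end{proof}

Put $R_n=T-t_n$. For $v\ge0$ define the stopping times
$$
\tau(v)=\min\big(\{n\ge0:R_n\le v\}\cup\{\lfloor2T\rfloor\}\big),\qquad\tau=\tau(0).
$$
On $\G$ we have $\tau\le T+s+1$ by (G3). So on $\G$, $\tau$ is the first $n$ with $|I_{n+s}|\le\eps$.

\begin{prop}\label{bootstrap}
For every $\gamma<1/2$ and all sufficiently large $T$,
$$
\bP(\G\cap\{D_\tau=0\})\le T^{-\gamma}.
$$
\end{prop}

\begin{proof}[Proof of Lemma \ref{key}]
The law of $E(\theta)$ is $\nu$. By Lemma \ref{clock}, and Proposition \ref{bootstrap} with a slightly larger $\gamma$, it suffices to show that $E$ is $\eps$-flat on $\G\cap\{D_\tau>0\}$.

On this event, Lemma \ref{depth} 2) and Proposition \ref{persist} show that $\tau-1$ and $\tau$ are regular, with factors $\rho/2$ and $\rho$ for some $\rho$. By Lemma \ref{regular} 2),
$$
2^{-s-2}/\rho\le|I_{\tau+s}|\le\eps<|I_{\tau+s-1}|\le2^{-s+6}/\rho.
$$
Hence $\kappa/\rho\ge T^2\eps$ and $\eta^{1/3}/\rho\le\eps/T$. Put $N=\tau+2s$. The first inequality of \eqref{flat} now follows from Lemma \ref{regular} 3). The second holds because
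$$
\nu([E-\eps,E+\eps])\ge\nu(I_{\tau+s})\ge2^{-\tau-s}=2^s2^{-N}.
$$
\end{proof}

Lemma \ref{depth} 3) bounds the chance of small depth at a prescribed level, whereas $\tau$ is random. To prove Proposition \ref{bootstrap} we predict $\tau$ in finitely many rounds. When $w$ scales remain, we can predict $\tau$ up to an error $w^{2/3}$, with a probability of failure that is small enough.

\begin{proof}[Proof of Proposition \ref{bootstrap}]
For $0<\alpha\le1$ consider the statement
\begin{equation}\tag{$H_\alpha$}
\bP(\G\cap\{D_\tau\le x\})\lessapprox x/\sqrt T\qquad\text{for all }x\ge T^{\alpha/2}.
\end{equation}
Here $A\lessapprox B$ means that $A\le\Lambda^CB$ for large $T$, where $C$ may depend on $\alpha$. The statement $(H_1)$ is trivial. We prove that $(H_\alpha)$ implies $(H_{2\alpha/3})$. Then $(H_\alpha)$ holds for arbitrarily small $\alpha$, and the proposition follows on taking $x=T^{\alpha/2}$.

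\smallskip
{\it Step 1: preliminary estimates.} Assume $(H_\alpha)$ and put $w=T^\alpha/2$. Let $w/2\le v\le2T$. On $\G$, (G3) and (G2) give
\begin{equation}\label{window}
\tau\le\tau(v)+2v,\qquad|D_n-D_{\tau(v)}|\le\Lambda\sqrt v\quad(\tau(v)\le n\le\tau).
\end{equation}
Let $A_v=\{D_{\tau(v)}\le2\Lambda\sqrt v\}$, which belongs to $\F_{\tau(v)}$. On $\G\cap A_v$ we have $D_\tau\le3\Lambda\sqrt v$. So by $(H_\alpha)$ and Lemma \ref{clock},
\begin{equation}\label{Av}
\bP(A_v)\lessapprox\sqrt{v/T}.
\end{equation}

Call a level $n$ {\it shallow} if $D_n\le\Lambda^2$. By Lemma \ref{depth} 1), if $D_i=0$ then $i-2\Lambda$ is shallow. Let $N_v$ be the number of shallow levels in $[\tau(v),\tau(v)+2v]$. Applying Lemma \ref{depth} 3) for each value of $\tau(v)$, we get
\begin{equation}\label{Nv}
\bE(N_v\mid\F_{\tau(v)})\le1+\sum_{1\le i\le2v}\Lambda^3i^{-1/2}\lessapprox\sqrt v.
\end{equation}

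\smallskip
{\it Step 2: large jumps are rare.} Call $i\ge0$ a {\it jump} if $R_{i-1}\ge w/2$ and $t_i-t_{i-1}>R_{i-1}/\Lambda^2$. Let $\mathcal J$ be the event that there is a jump. We claim that
\begin{equation}\label{jump}
\bP(\G\cap\mathcal J)\lessapprox T^{-1/2}.
\end{equation}

On $\G\cap\mathcal J$, let $i\le\tau$ be the first jump, and put $n=i-2\Lambda$. By Lemma \ref{clock} 1), $D_i=0$, so $n$ is shallow. As there is no earlier jump, $R_{i-1}\ge(1-\Lambda^{-2})^{2\Lambda}R_n\ge R_n/2$. Using Lemma \ref{clock} 1) again, we find $X_{n+2\Lambda}\ge R_n/(2\Lambda^2)$. We sum over the possible values of $n$, and use \eqref{X} and Markov's inequality conditionally on $\F_n$:
$$
\bP(\G\cap\mathcal J)\le2\Lambda^5\,\bE\sum_{-2\Lambda\le n\le2T}\frac{\mathbf 1\{n\text{ shallow},\ R_n\ge w/2\}}{R_n}.
$$
The terms with $n<0$ and the event $\G^c$ contribute $O(\Lambda/T)$ to the expectation. We group the other terms according to $v/2<R_n\le v$, where $v$ runs over the $O(s)$ numbers $2^lw/2\le2T$ with $l\ge0$. On $\G$, the levels of such a group lie in $[\tau(v),\tau]$. If one of them is shallow, then $A_v$ holds by \eqref{window}. By \eqref{Av} and \eqref{Nv}, the group contributes at most
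$$
\frac2v\,\bE(\mathbf 1_{A_v}N_v)\lessapprox\frac1v\sqrt{\frac vT}\sqrt v=T^{-1/2}.
$$
This proves \eqref{jump}.

\smallskip
{\it Step 3: predicting $\tau$.} In view of $(H_\alpha)$, we only need to treat $T^{\alpha/3}\le x\le T^{\alpha/2}$. Put
$$
m=\tau(w)+2\Lambda,\qquad n^*=m+\lceil R_m\rceil,\qquad Y=\sum_{\substack{\tau(w)\le n\le\tau(w)+2w\\ n\text{ shallow}}}X_{n+2\Lambda}.
$$
Then $m$ is a stopping time and $n^*$ is $\F_m$-measurable.

Suppose that $\G$ holds, that there is no jump, and that $D_\tau\le x$. By \eqref{window}, $A_w$ holds. Since $R_{\tau(w)-1}>w$ and there is no jump, induction gives
$$
R_m\ge(1-\Lambda^{-2})^{2\Lambda+1}w\ge w/2.
$$
In particular $m<\tau$. By Lemma \ref{clock} 2), \eqref{window} and (G3),
$$
\tau-1-m-s\le t_{\tau-1}-t_m<R_m\le t_\tau-t_m\le\tau-m+7+2Y.
$$
So $|\tau-n^*|\le2Y+s+8$. Also $n^*\le T+s+1$ by (G3). If $Y\le x^2$, then $|\tau-n^*|\le3x^2$, and (G2) gives $D_{n^*}\le\Lambda x$. We have shown that
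$$
\G\cap\mathcal J^c\cap\{D_\tau\le x\}\subset A_w\cap\Big(\{Y>x^2\}\cup\{R_m\ge w/2,\ D_{n^*}\le\Lambda x\}\Big).
$$

By \eqref{X} and \eqref{Nv}, $\bE(Y\mid\F_{\tau(w)})\lessapprox\sqrt w$. Since $x^3\ge w$, Markov's inequality gives
$$
\bP(Y>x^2\mid\F_{\tau(w)})\lessapprox\frac{\sqrt w}{x^2}\le\frac x{\sqrt w}.
$$
Applying Lemma \ref{depth} 3) for each value of $(m,n^*)$, we get
$$
\bP(R_m\ge w/2,\ D_{n^*}\le\Lambda x\mid\F_m)\lessapprox\frac x{\sqrt w}.
$$
Together with \eqref{Av} and \eqref{jump}, these bounds yield
$$
\bP(\G\cap\{D_\tau\le x\})\lessapprox\frac1{\sqrt T}+\sqrt{\frac wT}\,\frac x{\sqrt w}\le\frac{2x}{\sqrt T}.
$$
This is $(H_{2\alpha/3})$.
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{sec-5}

Of the lemmas above, this section uses only Lemmas \ref{germ} and \ref{cheb}. If $h_m(a)=0$, we define the {\it size} of the germ at $a$ as $\ell(a)=1/\rho_{m+3}(a)$. Close to one germ there are many others, and their sizes are controlled.

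\begin{lem}\label{nearby}
There is an absolute integer $K$ with the following property. If $a\in Z$, $0<\delta\le2^{-K}\ell(a)$ and $x\in[a-\delta,a+\delta]$, then there is $a'\in Z$ with
$$
|x-a'|\le4^{-K}\delta,\qquad\ell(a')\ge8^{-K}\delta.
$$
\end{lem}

\begin{proof}
Let $h_m(a)=0$, and choose $n$ with $1/2<\rho_n(a)\delta\le1$. Then $n\ge m+K$. For $K\ge k_0$, Lemma \ref{germ} shows that on $U=[a-2\delta,a+2\delta]$,
$$
h_n=2\cos\phi,\qquad0.45\le\delta\phi'\le1.1,\qquad|q_n|\le2^{-3K^2/4}.
$$
Put $p=2K+4$. For large $K$, Lemma \ref{cheb} gives
\begin{equation}\label{half}
|h_{n+i}-2\cos2^i\phi|\le1/2\quad\text{on }U,\qquad0\le i\le p+k_0.
\end{equation}
On $[x-4^{-K}\delta,x+4^{-K}\delta]$ the function $2^p\phi$ increases by more than $2\pi$. So $h_{n+p}$ has a zero $a'$ there.

By Lemma \ref{germ} at $a'$, the polynomial $h_{n+p+k_0}$ takes both values $2$ and $0$ on $U'=[a',a'+2^{4-k_0}\ell(a')]$. Suppose that $\ell(a')<8^{-K}\delta$. Then $U'\subset U$, and the oscillation of $2\cos2^{p+k_0}\phi$ on $U'$ is at most $2^{10-K}$. For $K>10$ this contradicts \eqref{half}.
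\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
We correct the two summands in turn, in the spirit of Newhouse's gap lemma (see \cite{PT}). Let $Z_1,Z_2$ be the sets $Z$ for the couplings $\lambda_1,\lambda_2$. Take $a_0\in Z_1$ and $a_1\in Z_2$, and put
$$
\delta_0=2^{-K}\min(\ell(a_0),\ell(a_1)),\qquad\delta_i=4^{-Ki}\delta_0.
$$
Let $E$ be real with $|E-a_0-a_1|\le\delta_0$. We construct points $a_i$, lying in $Z_1$ for even $i$ and in $Z_2$ for odd $i$, such that
$$
|E-a_i-a_{i+1}|\le\delta_i,\qquad\delta_i\le2^{-K}\ell(a_i).
$$
Given $a_i$ and $a_{i+1}$, apply Lemma \ref{nearby} with $a=a_i$, $x=E-a_{i+1}$ and $\delta=\delta_i$, and put $a_{i+2}=a'$. Then $|E-a_{i+1}-a_{i+2}|\le\delta_{i+1}$ and $\ell(a_{i+2})\ge8^{-K}\delta_i=2^K\delta_{i+2}$, as required.

By (K2), $a_i+a_{i+1}$ lies in the compact set $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$. Hence so does the limit $E$. Thus every point of $Z_1+Z_2$ is an interior point of $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$. By (K2) these points are dense in it, which proves the theorem.
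\end{proof}

\end{document}
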